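\documentclass{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=cyan,citecolor=cyan]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sing}{\operatorname{sing}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title[Singularities of stationary Yang-Mills connections]{Energy does not control the singular set of a stationary Yang-Mills connection}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We construct stationary Yang-Mills connections on the trivial $Sp(2)$-bundle over the Euclidean ball $B^5$ which satisfy $\int|F|^2<48\pi^2$ and have arbitrarily many singular points in $B^5_{1/2}$. It follows that in every dimension $n\ge5$ the energy gives no interior bound for the $(n-5)$-dimensional measure of the singular set. Thus the quantitative form of Tian's codimension five conjecture is false. In fact, the codimension four volume estimate given by $\varepsilon$-regularity cannot be improved.
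\end{abstract}
\maketitle

\section{Introduction}

Let $B^n$ be the Euclidean unit ball, $n\ge5$, and let $G$ be a compact matrix group. A connection $A$ on $B^n\times G$ has curvature $F_A=dA+A\wedge A$ and energy $\int|F_A|^2dx$. The Euler-Lagrange equation of the energy is the Yang-Mills equation
\begin{equation}\label{YM}
\delta^AF_A=0.
\end{equation}
A weak solution is called stationary if it is also critical under compactly supported deformations of the domain; see Definition \ref{def}. We write $\sing A$ for its singular set.

Stationary connections satisfy Price's monotonicity formula \cite{Price}. Small energy regularity theorems were proved for them by Tao and Tian \cite{TT}, Meyer and Rivi\`ere \cite{MR}, and Caniato and Rivi\`ere \cite{CR}, in several classes of weak connections. If the energy is at most $\Lambda$, these theorems and a covering argument give $\mathcal H^{n-4}(\sing A)=0$ and
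\begin{equation}\label{codim4}
\operatorname{Vol}\big(B_r(\sing A)\cap B_{1/2}\big)\le C(n,G,\Lambda)\,r^4,
\end{equation}
where $B_r(\sing A)$ is the $r$-neighborhood of $\sing A$. Tian \cite{Tian} conjectured that the singular set has codimension at least five. In dimension five, Petrache and Rivi\`ere \cite{PR} showed that minimizers have isolated singularities. For stationary connections, Wang \cite{Wang} proved that the quantitative strata $S^k_\epsilon(A)$ are rectifiable, with $k$-dimensional measure bounded in terms of $\Lambda$ and $\epsilon$.

For energy minimizing harmonic maps the expected codimension is three, and it holds with an estimate. The singular points are counted by Almgren and Lieb \cite{AL} for maps from $B^3$ to $S^2$, and Naber and Valtorta \cite{NV} bound the $(n-3)$-dimensional measure of the singular set by a function of the energy in general. The corresponding quantitative form of Tian's conjecture asks whether stationary Yang-Mills connections satisfy
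\begin{equation}\label{codim5}
\mathcal H^{n-5}(\sing A\cap B_{1/2})\le C(n,G,\Lambda).
\end{equation}
Jiang, Li and Yu \cite{JLY} have recently found stationary harmonic maps with singular sets of dimension $n-2$. Their examples concern a different equation and do not decide \eqref{codim5}.

We show that \eqref{codim5} fails, already for the flat metric in dimension five. We regard $Sp(2)$ as a subgroup of $SU(4)$ and normalize the energy so that an instanton of charge one on $\R^4$ has energy $8\pi^2$.

\begin{theorem}\label{main}
For every integer $N\ge1$ there is a stationary Yang-Mills connection $A_N\in W^{1,2}(B^5)\cap L^4(B^5)$ on $B^5\times Sp(2)$ such that
\begin{align*}
\int_{B^5}|F_{A_N}|^2dx<48\pi^2,\qquad
\sing A_N=\Big\{\Big(0,\frac jN\Big)\in\R^4\times\R:\ j\in\Z,\ |j|<N\Big\}.
\end{align*}
The connection is smooth outside these points, and $|F_{A_N}|(x)\le C_N|x-p|^{-2}$ near each singular point $p$.
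\end{theorem}

In particular, the $A_N$ are admissible in the sense of \cite{Tian,TT}. Their singular sets converge to a segment, which has codimension four. This rules out every uniform improvement of \eqref{codim4}.

\begin{theorem}\label{alldim}
Let $n\ge5$. There are constants $\Lambda_n,c_n>0$ and, for every $N\ge2$, a stationary Yang-Mills connection $A$ on $B^n\times Sp(2)$ with energy at most $\Lambda_n$ such that
\begin{align*}
\mathcal H^{n-5}(\sing A\cap B_{1/2})\ge c_nN,\qquad
\operatorname{Vol}\big(B_{1/N}(\sing A)\cap B_{1/2}\big)\ge c_nN^{-4}.
\end{align*}
Hence \eqref{codim5} is false, and $r^4$ in \eqref{codim4} cannot be replaced by any function which is $o(r^4)$.
\end{theorem}

Each of our connections has a singular set of codimension exactly five. We do not settle Tian's conjecture on the Hausdorff dimension of the singular set of a single connection, and we do not decide \eqref{codim5} for $G=SU(2)$.

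The following heuristic picture explains the construction. Take the product of an instanton of scale $\mu$ with a line, and place inside it a much thinner anti-instanton of variable scale $\lambda(t)$. For a suitable relative orientation the two attract each other, an effect used by Taubes \cite{Taubes}. To leading order $\lambda''+6\mu^{-2}\lambda=0$, so the inner tube closes up at two singular points whose distance is comparable to $\mu$. We repeat this spindle periodically, with gaps as long as the spindles. The tips carry nonzero forces, so the resulting $SU(2)$-connection is not stationary. We therefore add a second copy whose spindles fill the gaps of the first. Cancelling forces between the summands of a direct sum is a device of Han, Li and Wen \cite{HLW}, who apply it to cones to show that stationarity can be lost under weak convergence.

The proof is variational. Section 3 reduces the problem to a scalar equation in two variables. In Section 4 we solve that equation by minimizing a relaxed energy, of the kind used for harmonic maps in \cite{BBC,HLP}, under a constraint on the derivative along the line. As in \cite{BL}, the Lagrange multiplier is removed by a dilation.

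\section{Preliminaries}

For $G\subset SU(m)$ we use the inner product $\langle\xi,\eta\rangle=-\operatorname{tr}(\xi\eta)$ on its Lie algebra. If $A$ is a connection on an open set $U\subset\R^n$ and $F_A=\sum_{i<j}F_{ij}dx^i\wedge dx^j$, we put
\begin{align*}
|F_A|^2=\sum_{i<j}|F_{ij}|^2,\qquad (T_A)_{ij}=|F_A|^2\delta_{ij}-2\sum_k\langle F_{ik},F_{jk}\rangle.
\end{align*}
A gauge transformation $\gamma$ acts by $\gamma\cdot A=\gamma A\gamma^{-1}-d\gamma\,\gamma^{-1}$. Both $|F_A|^2$ and the stress tensor $T_A$ are gauge invariant and additive under direct sums.

\begin{definition}\label{def}
A connection $A\in W^{1,2}_{\rm loc}(U)\cap L^4_{\rm loc}(U)$ is a stationary Yang-Mills connection if
\begin{enumerate}
\item[(i)] $\int_U\langle F_A,d^A\varphi\rangle dx=0$ for all smooth compactly supported Lie algebra valued $1$-forms $\varphi$;
\item[(ii)] $\int_U\sum_{i,j}(T_A)_{ij}\partial_iX^jdx=0$ for all $X\in C_c^\infty(U,\R^n)$.
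\end{enumerate}
A point belongs to $\sing A$ if it has no neighborhood in which $A$ is gauge equivalent to a smooth connection.
\end{definition}

A smooth solution of \eqref{YM} satisfies $\operatorname{div}T_A=0$. At an isolated singularity we shall obtain (ii) from a symmetry of $T_A$.

\begin{lemma}\label{symmetry}
Let $Z$ be a closed discrete subset of $U\subset\R^5$, and let $A\in W^{1,2}_{\rm loc}(U)\cap L^4_{\rm loc}(U)$ be a smooth solution of \eqref{YM} on $U\setminus Z$. Suppose that for each $p\in Z$ we have $T_A(2p-x)=T_A(x)$ for $x\ne p$ near $p$. Then $A$ is a stationary Yang-Mills connection on $U$.
\end{lemma}

\begin{proof}
We may assume that the supports of $\varphi$ and $X$ meet $Z$ in at most one point $p$. Let $\eta$ be a cut-off function which is radial about $p$, equals $1$ on $B_\epsilon(p)$, vanishes outside $B_{2\epsilon}(p)$, and satisfies $|d\eta|\le C/\epsilon$. Identity (i) holds for $(1-\eta)\varphi$, and $\|d^A(\eta\varphi)\|_{L^2}\to0$ as $\epsilon\to0$. This proves (i).

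For (ii), write
\begin{align*}
X=(1-\eta)X+\eta X(p)+\eta\,(X-X(p)).
\end{align*}
The first term contributes zero because it vanishes near $Z$. The second contributes zero because $T_A$ is even and $d\eta$ is odd about $p$. The gradient of the third is bounded independently of $\epsilon$, so its contribution is at most $C\int_{B_{2\epsilon}(p)}|F_A|^2$ in absolute value, and this tends to zero.
\end{proof}

\section{Equivariant Yang-Mills connections}

In this section we show how a periodic solution of a scalar equation produces a stationary connection with a periodic singular set.

Write $x=(y,t)\in\mathbb H\times\R=\R^5$, $\rho=|y|$ and $r=|x|$. We identify $SU(2)$ with the unit quaternions, so that $\mathbf i,\mathbf j,\mathbf k\in\mathfrak{su}(2)$ have squared norm $2$. Away from the axis $\{\rho=0\}$ set
\begin{align*}
q=\frac y\rho,\qquad\theta=q^{-1}dq=\frac{\im(\bar y\,dy)}{\rho^2},\qquad A_f=\frac{1+f}2\,\theta,
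\end{align*}
where $f=f(\rho,t)$ is a smooth real function. This is the ansatz of \cite{BPST} with one additional variable. From $d\theta=-\theta\wedge\theta$ we get
\begin{equation}\label{curvature}
F_{A_f}=\frac12df\wedge\theta-\frac{1-f^2}4\,\theta\wedge\theta,\qquad
|F_{A_f}|^2=\frac32\left(\frac{f_\rho^2+f_t^2}{\rho^2}+\frac{(1-f^2)^2}{\rho^4}\right).
\end{equation}
Thus, on rotationally symmetric sets,
\begin{equation}\label{energy}
\int|F_{A_f}|^2dx=3\pi^2\iint\big(\rho^2f_\rho^2+\rho^2f_t^2+(1-f^2)^2\big)\frac{d\rho}\rho\,dt.
\end{equation}
The connection $A_f$ is invariant under the rotations $y\mapsto q_1yq_2^{-1}$, lifted by the constant gauge transformations $q_2$. By Schur's lemma, every invariant $\mathfrak{su}(2)$-valued $1$-form is a function of $(\rho,t)$ times $\theta$. This applies to $\delta^{A_f}F_{A_f}$. Hence \eqref{YM} for $A_f$ is equivalent to the Euler-Lagrange equation of \eqref{energy}, namely
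\begin{equation}\label{scalar}
Lf+2f(1-f^2)=0,\qquad L=(\rho\partial_\rho)^2+\rho^2\partial_t^2.
\end{equation}
Throughout this section, a \emph{solution} is a smooth solution of \eqref{scalar} on a subset of $\{\rho>0\}$ with values in $[-1,1]$.

Put $v_\pm=(1\pm f)/\rho^2$. Then
\begin{equation}\label{gauges}
A_f=\frac{v_+}2\im(\bar y\,dy),\qquad q\cdot A_f=\frac{v_-}2\im(y\,d\bar y).
\end{equation}
We also regard functions of $(\rho,t)$ as functions on $\R^6\times\R$ which are radial in the first factor, and we denote the Laplacian of $\R^7$ by $\Delta$. Since
\begin{equation}\label{seven}
(L-4)(\rho^2v)=\rho^4\Delta v,
\end{equation}
equation \eqref{scalar} becomes
\begin{equation}\label{veq}
\Delta v_\pm=-6v_\pm^2+2\rho^2v_\pm^3.
\end{equation}
In particular $|\Delta v_\pm|\le6v_\pm^2$, because $0\le\rho^2v_\pm\le2$.

\begin{lemma}\label{axis}
Let $f$ be a solution on $(0,\rho_0)\times I$, where $I$ is an open interval. If $f\to\mp1$ as $\rho\to0$, locally uniformly in $I$, then $v_\pm$ extends smoothly across $\{0\}\times I$ in $\R^6\times\R$, and hence also in $\R^4\times\R$.
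\end{lemma}

\begin{proof}
Replacing $f$ by $-f$ if necessary, assume that $h=1+f\to0$. We have $Lh=2(1-h)(2-h)h$. Given $t_0\in I$, choose $\delta\le\frac19$ so small that $h\le1$ and $Lh\ge3h$ on
\begin{align*}
Q=(0,\delta]\times[t_0-2\delta,t_0+2\delta].
\end{align*}
For $|t_1-t_0|\le\delta$, the function $\beta=\delta^{-2}(\rho^{3/2}+(t-t_1)^2)$ satisfies
\begin{align*}
L\beta=\delta^{-2}\big(\tfrac94\rho^{3/2}+2\rho^2\big)\le3\beta\quad\text{in }Q,
\end{align*}
and $h\le\beta$ on $\partial Q$. The maximum principle gives $h\le\beta$, so $h(\rho,t_1)\le\delta^{-2}\rho^{3/2}$.

Therefore $v_+=O(\rho^{-1/2})$, and the right side of \eqref{veq} is $O(\rho^{-1})$. As the axis has codimension six in $\R^7$, a cut-off argument shows that \eqref{veq} holds across it in the sense of distributions, with right side in $L^5_{\rm loc}$. Hence $v_+\in W^{2,5}_{\rm loc}$ is H\"older continuous, and Schauder theory shows that it is smooth.
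\end{proof}

Let $D_R=\{(\rho,t):\rho>0,\ r<R\}$.

\begin{lemma}\label{comparison}
Let $g\le f$ be two different solutions on $D_R$. For every $R'<R$ there is $c>0$ such that $f-g\ge c\rho^2$ on $D_{R'}$.
\end{lemma}

\begin{proof}
We have $L(f-g)=2(f^2+fg+g^2-1)(f-g)\le4(f-g)$. By \eqref{seven}, $(f-g)/\rho^2$ is a nonnegative superharmonic function on a ball of $\R^7$ with the axis removed. The axis is polar, so this function has a superharmonic extension to the ball. The extension is lower semicontinuous, and it is positive by the strong minimum principle.
\end{proof}

Next we consider a point at which the limit of $f$ on the axis changes sign.

\begin{lemma}\label{tip}
Let $f$ be a solution on $D_{2R}$. Suppose that, as $\rho\to0$, $f\to1$ locally uniformly for $t<0$ and $f\to-1$ locally uniformly for $t>0$. Then, near the origin,
\begin{align*}
v_\pm+r|\nabla v_\pm|\le Cr^{-2}\quad\text{on }\{\pm t\ge-r/2\}.
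\end{align*}
\end{lemma}

\begin{proof}
Lemma \ref{comparison}, applied with the constant solutions $\pm1$, gives $1\pm f\ge c\rho^2$ on $D_R$. So we may write $f=\tanh w$, and \eqref{scalar} becomes
\begin{align*}
Lw=2\big(\rho^2w_\rho^2+\rho^2w_t^2-1\big)\tanh w.
\end{align*}
The function
\begin{align*}
\sigma=\log\frac{r-t}\rho=\log\frac\rho{r+t}
\end{align*}
satisfies $\rho\sigma_\rho=t/r$ and $\sigma_t=-1/r$. Hence $\rho^2(\sigma_\rho^2+\sigma_t^2)=1$ and $L\sigma=0$. Put $\sigma_\delta(\rho,t)=\sigma(\rho,t+\delta)$ for $\delta>0$. Then $\sigma_\delta\le\sigma$, and $\tanh(\sigma_\delta-b)$ is a solution for every $b\in\R$.

We claim that $w-\sigma$ is bounded below on $D_R$. On $D_R$ we have
\begin{equation}\label{b1}
w\ge\log\rho-C,\qquad\sigma\le-\log\rho+C.
\end{equation}
By Lemma \ref{axis}, for every $\delta>0$,
\begin{equation}\label{b2}
1-f\le C_\delta\rho^2,\quad w\ge-\log\rho-C_\delta\qquad\text{on }D_R\cap\{t\le0,\ r\ge\delta/2\}.
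\end{equation}
On $D_R\setminus D_{R/2}$ we have $\sigma\le\log\rho+C$ where $t\ge0$. Together with \eqref{b1} and \eqref{b2}, this gives a constant $b_0$ such that
\begin{equation}\label{b3}
w-\sigma_\delta\ge w-\sigma\ge-b_0\quad\text{on }D_R\setminus D_{R/2}\quad\text{for all }\delta>0.
\end{equation}

Fix $\delta>0$. Since $\sigma_\delta\le\log(\rho/\delta)$ for $t\ge-\delta/2$, the same estimates show that $b=-\inf_{D_R}(w-\sigma_\delta)$ is finite. Suppose that $b>b_0$, and let $g=\tanh(\sigma_\delta-b)$. Then $g\le f$, and $g\ne f$ by \eqref{b3}. Lemma \ref{comparison} gives $f-g\ge c\rho^2$ on $D_{R/2}$. Both factors in
\begin{align*}
e^{2(w-\sigma_\delta+b)}=\frac{1+f}{1+g}\cdot\frac{1-g}{1-f}
\end{align*}
are at least $1$. Where $t\ge-\delta/2$ we have $1+g\le C\rho^2$, and where $t\le-\delta/2$ we have $1-f\le C\rho^2$. So at each point of $D_{R/2}$ one of the factors is at least $1+c/C$. In view of \eqref{b3}, this contradicts the definition of $b$. Thus $b\le b_0$, and the claim follows on letting $\delta\to0$.

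Consequently $1-f\le2e^{-2w}\le C\rho^2(r-t)^{-2}$. Applying this also to $-f(\rho,-t)$, we find
\begin{align*}
v_\pm\le C(r\pm t)^{-2}\quad\text{on }D_R.
\end{align*}
The lemma follows from $|\Delta v_\pm|\le6v_\pm^2$ and the interior gradient estimate on balls of radius $r/10$ in $\R^7$.
\end{proof}

\begin{proposition}\label{sum}
Let $f$ be a solution on $(0,2)\times\R$ which is $2\ell$-periodic in $t$. Suppose that, as $\rho\to0$, $f\to1$ locally uniformly in $(-\ell,0)$ and $f\to-1$ locally uniformly in $(0,\ell)$. Put
\begin{align*}
\check f(\rho,t)=f(\rho,-t),\qquad U=\{\rho<2\}\subset\R^5,\qquad Z=\{0\}\times\ell\Z.
\end{align*}
Then there is a stationary Yang-Mills connection $A$ on $U\times Sp(2)$ which is gauge equivalent to $A_f\oplus A_{\check f}$ away from the axis. It is smooth on $U\setminus Z$, its singular set is $Z$, and near each $p\in Z$,
\begin{equation}\label{Abound}
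|A|^2+|\nabla A|\le C|x-p|^{-2}.
\end{equation}
\end{proposition}

\begin{proof}
Choose a smooth function $\chi_0$ with $\chi_0=0$ on $(-\infty,-1]$ and $\chi_0=\frac\pi2$ on $[1,\infty)$. Away from the axis define
\begin{align*}
\chi=\chi_0\Big(\frac{\ell\sin(\pi t/\ell)}\rho\Big),\qquad
P=\begin{pmatrix}\cos\chi&-\sin\chi\\ \sin\chi&\cos\chi\end{pmatrix},\qquad
\gamma=P\begin{pmatrix}q&0\\0&1\end{pmatrix}P^{-1}\in Sp(2),
\end{align*}
and let $A=\gamma\cdot(A_f\oplus A_{\check f})$. Near an open segment of the axis on which $f\to1$ and $\check f\to-1$, we have $\chi=0$ and $A=(q\cdot A_f)\oplus A_{\check f}$. Near the other segments $\chi=\frac\pi2$ and $A=A_f\oplus(q\cdot A_{\check f})$. By \eqref{gauges} and Lemma \ref{axis}, $A$ extends to a smooth solution of \eqref{YM} on $U\setminus Z$.

By periodicity,
\begin{equation}\label{swap}
\check f(\rho,j\ell-t)=f(\rho,j\ell+t)\quad\text{for all }j\in\Z.
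\end{equation}
We prove \eqref{Abound} at $p=0$. The argument at the other points is the same, with $f$ and $\check f$ interchanged when $j$ is odd. Near the origin, $\chi=0$ on $\{t\le-r/2\}$ and $\chi=\frac\pi2$ on $\{t\ge r/2\}$. On these sets \eqref{Abound} follows from \eqref{gauges} and Lemma \ref{tip}. On $\{|t|\le r/2\}$, the same lemma gives the bound for $A_f\oplus A_{\check f}$, and $|\nabla^k\gamma|\le Cr^{-k}$ for $k=1,2$. This proves \eqref{Abound}. Since $r^{-4}$ is locally integrable in $\R^5$, we get $A\in W^{1,2}_{\rm loc}(U)\cap L^4_{\rm loc}(U)$.

Let $p\in Z$. The form $\theta$ is invariant under $y\mapsto-y$, so by \eqref{swap} the isometry $x\mapsto2p-x$ interchanges $A_f$ and $A_{\check f}$. Its differential is $-I$. Hence $T_A=T_{A_f}+T_{A_{\check f}}$ satisfies $T_A(2p-x)=T_A(x)$, and $A$ is stationary by Lemma \ref{symmetry}.

Finally, $f$ has a zero on every small sphere about $p$. At such a zero, \eqref{curvature} gives $|F_A|^2\ge\frac32|x-p|^{-4}$. So $|F_A|$ is unbounded near $p$, and $p\in\sing A$.
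\end{proof}

\section{The construction of a periodic chain of singularities}

In this section we find solutions to which Proposition \ref{sum} applies, with arbitrarily short period and bounded energy per unit length. We work in a logarithmic radial variable $s\in(-\infty,S]$, where $S\ge1$ is fixed. Put
\begin{align*}
\Phi(z)=z-\frac{z^3}3,\qquad e_0=2\Phi(\tanh S)+\frac43<\frac83.
\end{align*}
For a locally absolutely continuous function $\phi$ on $(-\infty,S]$ with $\phi(S)=\tanh S$, let
\begin{align*}
e(\phi)=\int_{-\infty}^S\big(\phi'^2+(1-\phi^2)^2\big)ds.
\end{align*}
If $e(\phi)<\infty$, then $|\phi'||1-\phi^2|$ is integrable. So $\phi$ has a limit at $-\infty$, which must be $1$ or $-1$. We set $\tau(\phi)=1$ in the first case and $\tau(\phi)=0$ in the second.

\begin{lemma}\label{slice}
If $e(\phi)<\infty$, then
\begin{equation}\label{square}
\int_{-\infty}^S\big(\phi'\mp(1-\phi^2)\big)^2ds=e(\phi)\mp\Big(e_0-\frac83\tau(\phi)\Big).
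\end{equation}
Moreover:
\begin{enumerate}
\item[(i)] If $\tau(\phi)=0$, then $e(\phi)\ge e_0$, with equality exactly for $\phi=\tanh s$.
\item[(ii)] If $\tau(\phi)=1$ and $\phi(s_0)=z\in[-1,0)$ for some $s_0$, then $e(\phi)\ge e_0-4\Phi(z)>e_0$. For $s_0<0$ and $z=\tanh s_0$, the function $\phi=\max\{\tanh s,\tanh(2s_0-s)\}$ has $e(\phi)=e_0-4\Phi(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identity \eqref{square} follows from $\phi'(1-\phi^2)=\Phi(\phi)'$ and $\Phi(\pm1)=\pm\frac23$, and it implies (i). For (ii), bound the integrand of $e$ from below by $-2\Phi(\phi)'$ on $(-\infty,s_0)$ and by $2\Phi(\phi)'$ on $(s_0,S)$. Both bounds are equalities for the stated function.
\end{proof}

Let $\Sigma=(-\infty,S)\times(0,2)$. We consider functions $u(s,t)$ which belong to $W^{1,2}((-R,S)\times(0,2))$ for every $R>0$ and satisfy $u(S,\cdot)=\tanh S$. Define
\begin{align*}
E(u)=\int_\Sigma\big(u_s^2+(1-u^2)^2\big),\qquad
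K(u)=\int_\Sigma e^{2s}u_t^2,\qquad
M(u)=\frac12\int_0^2\!\!\int_{-2}^{-1}|1+u|\,ds\,dt.
\end{align*}
For $\epsilon>0$, let $\mathcal X_\epsilon$ be the set of these functions with
\begin{align*}
E(u)<\infty,\qquad K(u)\le\epsilon^2,\qquad M(u)\le\tfrac12.
\end{align*}
For $u\in\mathcal X_\epsilon$ put
\begin{align*}
a(u)=\int_0^2\tau(u(\cdot,t))\,dt,\qquad
J(u)=E(u)+K(u)-2e_0-\frac83\min\{a(u),2-a(u)\}.
\end{align*}
Weak convergence will mean weak $W^{1,2}$ convergence on every rectangle $(-R,S)\times(0,2)$. The quantity $a$ is not weakly continuous. However, \eqref{square} shows that each of $E+\frac83a$ and $E-\frac83a$ is, up to a constant, the squared $L^2$ norm of $u_s\mp(1-u^2)$. Both are therefore weakly lower semicontinuous, and so is
\begin{equation}\label{lsc}
J=\max\Big\{E-\frac83a,\ E+\frac83a-\frac{16}3\Big\}+K-2e_0.
\end{equation}

\begin{lemma}\label{existence}
For every $\epsilon>0$, the functional $J$ has a minimizer $u_\epsilon$ in $\mathcal X_\epsilon$ which takes values in $[-1,1]$ and is nonincreasing in $t$. Moreover, $J(u_\epsilon)<0$.
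\end{lemma}

\begin{proof}
We first show that the infimum is negative. For small $\alpha>0$ let $\lambda(t)=\alpha\cos(\pi t/2)$, and define
\begin{align*}
u(s,t)=\begin{cases}\max\{\tanh s,\ \tanh(\log\lambda(t)-s)\},&0<t<1,\\ \tanh s,&1\le t<2.\end{cases}
\end{align*}
Then $a(u)=1$. Also $u=\tanh s$ for $s\ge\frac12\log\alpha$, so $M(u)\le1-\tanh1<\frac14$. For $t<1$ we apply Lemma \ref{slice}(ii) with $z=\frac{\lambda-1}{\lambda+1}$ and obtain
\begin{align*}
e(u(\cdot,t))=e_0+\frac83-\frac43(1+z)^2(2-z)=e_0+\frac83-16\lambda^2+O(\lambda^3).
\end{align*}
With $\varrho=e^s$ we have $\tanh(\log\lambda-s)=\frac{\lambda^2-\varrho^2}{\lambda^2+\varrho^2}$. Hence
\begin{align*}
\int_{-\infty}^Se^{2s}u_t^2\,ds\le\lambda'^2\int_0^\infty\frac{16\lambda^2\varrho^5}{(\lambda^2+\varrho^2)^4}\,d\varrho=\frac83\lambda'^2.
\end{align*}
Thus $u\in\mathcal X_\epsilon$ for small $\alpha$, and
\begin{align*}
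J(u)\le\int_0^1\Big(\frac83\lambda'^2-16\lambda^2\Big)dt+O(\alpha^3)=\Big(\frac{\pi^2}3-8\Big)\alpha^2+O(\alpha^3)<0.
\end{align*}

Now let $u\in\mathcal X_\epsilon$ be arbitrary. Truncating $u$ at $\pm1$ preserves $a$ and does not increase $E$, $K$ or $M$. So assume $|u|\le1$, and let $u^*(s,\cdot)$ be the nonincreasing rearrangement of $u(s,\cdot)$ on $(0,2)$. This rearrangement preserves distribution functions, is a contraction of $L^2(0,2)$, and does not increase $\int_0^2u_t^2dt$; see \cite[Chapter II]{Kawohl}. The contraction property, applied to difference quotients in $s$, gives $\int_\Sigma(u^*_s)^2\le\int_\Sigma u_s^2$. Hence $E$ and $K$ do not increase, while $M$ and the boundary value are unchanged. The number $a$ is unchanged as well, since
\begin{align*}
a(u)=\lim_{s\to-\infty}\frac12\int_0^2(1+u(s,t))\,dt.
\end{align*}
We can therefore choose a minimizing sequence with values in $[-1,1]$ which is nonincreasing in $t$. Along it $E$ and $K$ are bounded, so a subsequence converges weakly. The limit lies in $\mathcal X_\epsilon$, has the same two properties, and is a minimizer by the lower semicontinuity of \eqref{lsc}.
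\end{proof}

Since $e_0<\frac83$ and $\Phi(-1)=-\frac23$, we can fix $z_0\in(-1,0)$ with
\begin{equation}\label{z0}
2e_0+\frac{16}3+4\Phi(z_0)<8.
\end{equation}

\begin{lemma}\label{small}
If $\epsilon$ is sufficiently small, then $M(u_\epsilon)<\frac12$, and $\operatorname{ess\,inf}_su_\epsilon(s,t)<z_0$ for every $t\in[0,2]$.
\end{lemma}

\begin{proof}
We have $E(u_\epsilon)<2e_0+\frac83$. Let $u_0$ be a weak limit of $u_\epsilon$ along a sequence $\epsilon\to0$. Then $K(u_0)=0$, so $u_0(s,t)=\phi(s)$ and $a(u_0)\in\{0,2\}$. By lower semicontinuity,
\begin{align*}
2(e(\phi)-e_0)=J(u_0)\le0.
\end{align*}
Since $M(u_0)\le\frac12$, the function $\phi$ takes a value in $[-1,-\frac12]$. Lemma \ref{slice} now forces $\phi=\tanh s$. Hence $u_\epsilon\to\tanh s$ in $L^2$ on each rectangle, and $M(u_\epsilon)\to M(\tanh)<\frac14$. For all $t,t'\in[0,2]$ the traces of $u_\epsilon$ satisfy
\begin{align*}
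\|u_\epsilon(\cdot,t)-u_\epsilon(\cdot,t')\|_{L^2(-R,S)}\le\sqrt2\,e^R\epsilon.
\end{align*}
So $u_\epsilon(\cdot,t)\to\tanh$ in $L^2(-R,S)$, uniformly in $t$. Choosing $R$ with $\tanh(-R)<z_0$ gives the second assertion.
\end{proof}

From now on we fix such an $\epsilon$ and write
\begin{align*}
u=u_\epsilon,\qquad a=a(u),\qquad e(t)=e(u(\cdot,t)),\qquad k(t)=\int_{-\infty}^Se^{2s}u_t^2\,ds.
\end{align*}
By Lemmas \ref{slice} and \ref{small}, $e(t)\ge e_0$ for all $t$. Since $J(u)<0$, it follows that $0<a<2$, and in particular $u_t\not\equiv0$. Because $u$ is nonincreasing in $t$, its limit at $s=-\infty$ is $1$ for almost every $t<a$ and $-1$ for almost every $t>a$.

\begin{proposition}\label{profile}
Extend $u$ to an even, $4$-periodic function of $t\in\R$. Then $u$ is smooth on $(-\infty,S]\times\R$, and for some $\kappa\ge1$,
\begin{equation}\label{EL}
u_{ss}+\kappa e^{2s}u_{tt}+2u(1-u^2)=0.
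\end{equation}
As $s\to-\infty$, $u\to1$ locally uniformly in $(-1,1)$ and $u\to-1$ locally uniformly in $(1,3)$. Moreover,
\begin{equation}\label{eight}
E(u)+\kappa K(u)<8.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the equation.} Let $\mathcal D=C_c^\infty((-\infty,S)\times[0,2])$. Since $u_t\not\equiv0$, there is $\zeta_0\in\mathcal D$ with $\int_\Sigma e^{2s}u_t\,\partial_t\zeta_0\ne0$. Given $\zeta\in\mathcal D$, consider the two-parameter family $u+\nu\zeta_0+b\zeta$. Along this family $a$ is constant, and the constraint on $M$ is inactive near $(\nu,b)=(0,0)$. As $\partial_\nu K\ne0$, the Lagrange multiplier rule for the constraint $K\le\epsilon^2$ gives $\kappa\ge1$ such that
\begin{equation}\label{multiplier}
d\big(J+(\kappa-1)K\big)=0\quad\text{at }u.
\end{equation}
The $\nu$-component of \eqref{multiplier} determines $\kappa$, so $\kappa$ does not depend on $\zeta$. The $b$-component says that $u$ is a weak solution of \eqref{EL} with Neumann conditions at $t=0$ and $t=2$. The reflected function is then a bounded weak solution on $(-\infty,S)\times\R$ with constant boundary values. It is smooth up to $s=S$ by elliptic regularity.

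\emph{Step 2: a conservation law.} By monotonicity in $t$ and the bound $|u|\le1$, we have $u\to1$ locally uniformly in $(-a,a)$ and $u\to-1$ locally uniformly in $(a,4-a)$. The substitution $\rho=\sqrt\kappa\,e^s$ turns \eqref{EL} into \eqref{scalar}. By Lemma \ref{axis}, $1-u^2$ and all derivatives of $u$ in $s$ and $t$ are $O(e^{2s})$, locally uniformly in these two intervals. There we may differentiate under the integral sign and integrate by parts. Using \eqref{EL} and $u_t(S,t)=0$, we get
\begin{align*}
\frac d{dt}\big(e(t)-\kappa k(t)\big)=2\big[u_su_t\big]_{s=-\infty}^{s=S}=0.
\end{align*}
Thus $e-\kappa k$ equals a constant $H_1$ on $[0,a)$ and a constant $H_2$ on $(a,2]$. Since $k(0)=k(2)=0$, Lemmas \ref{slice} and \ref{small} give
\begin{equation}\label{flux}
H_1=e(0)\ge e_0-4\Phi(z_0)>e_0,\qquad H_2=e(2)\ge e_0.
\end{equation}
Integrating in $t$, we also have
\begin{equation}\label{total}
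E(u)-\kappa K(u)=aH_1+(2-a)H_2.
\end{equation}

\emph{Step 3: $a=1$.} Suppose that $a\ne1$. For $b$ near $a$, let $\Psi_b$ be the piecewise affine homeomorphism of $[0,2]$ which maps $[0,b]$ onto $[0,a]$ and $[b,2]$ onto $[a,2]$. Put
\begin{align*}
u_{\nu,b}(s,t)=(u+\nu\zeta_0)(s,\Psi_b(t)).
\end{align*}
Let $E_1(\nu),K_1(\nu)$ be the contributions of $\{t<a\}$ to $E(u+\nu\zeta_0)$ and $K(u+\nu\zeta_0)$, and let $E_2(\nu),K_2(\nu)$ be those of $\{t>a\}$. Then $a(u_{\nu,b})=b$ and
\begin{align*}
E(u_{\nu,b})=\frac baE_1(\nu)+\frac{2-b}{2-a}E_2(\nu),\qquad
K(u_{\nu,b})=\frac abK_1(\nu)+\frac{2-a}{2-b}K_2(\nu).
\end{align*}
Since $a\ne1$, both $J$ and $K$ are smooth functions of $(\nu,b)$ near $(0,a)$. Also $M(u_{\nu,b})<\frac12$ there. Hence \eqref{multiplier} holds for this family too, with the same $\kappa$ because the $\nu$-direction is the same. Its $b$-component reads
\begin{align*}
H_1-H_2=\frac{E_1(0)-\kappa K_1(0)}a-\frac{E_2(0)-\kappa K_2(0)}{2-a}
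=\begin{cases}\frac83,&a<1,\\[2pt]-\frac83,&a>1.\end{cases}
\end{align*}
By \eqref{flux}, we get $H_1\ge e_0+\frac83$ if $a<1$, and $H_2\ge e_0+\frac83$ if $a>1$. In both cases \eqref{total} yields
\begin{align*}
E(u)\ge2e_0+\frac83\min\{a,2-a\}.
\end{align*}
This contradicts $J(u)<0$. Therefore $a=1$, and the limits of $u$ are as stated.

\emph{Step 4: the energy.} From $J(u)<0$ we have $E(u)<2e_0+\frac83$. By \eqref{total}, \eqref{flux} and \eqref{z0},
\begin{align*}
E(u)+\kappa K(u)=2E(u)-H_1-H_2<2e_0+\frac{16}3+4\Phi(z_0)<8.
\end{align*}
This proves \eqref{eight}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Proposition \ref{profile} with $S=\log(4N)$, and define
\begin{align*}
f(\rho,t)=u\Big(\log\frac{2N\rho}{\sqrt\kappa},\ 2Nt+1\Big).
\end{align*}
Since $\kappa\ge1$, this function is defined for $0<\rho<2$. It solves \eqref{scalar} by \eqref{EL}, and it satisfies the hypotheses of Proposition \ref{sum} with $\ell=\frac1N$. Let $A_N$ be the restriction to $B^5$ of the resulting connection. As $\overline{B^5}\subset U$, that proposition gives every assertion of the theorem except the energy bound.

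The interval $(-1,1)$ consists of $N$ periods of $f$, and the mean of $e+\kappa k$ over a period is $\frac12(E(u)+\kappa K(u))$. By \eqref{energy} and \eqref{eight},
\begin{align*}
\int_{B^5}|F_{A_f}|^2dx\le3\pi^2\int_{-1}^1(e+\kappa k)(2Nt+1)\,dt=3\pi^2\big(E(u)+\kappa K(u)\big)<24\pi^2.
\end{align*}
The same holds for $A_{\check f}$. Adding the two estimates completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{alldim}]
Let $A$ be the pullback of $A_N$ to $B^5\times\R^{n-5}$, restricted to $B^n$. Its curvature has no components in the additional directions and does not depend on the additional variables. Integrating the test fields in Definition \ref{def} over these variables reduces (i) and (ii) for $A$ to the same identities for $A_N$. Thus $A$ is stationary. Its energy is at most $\Lambda_n=2^{n-5}\cdot48\pi^2$, and
\begin{align*}
\sing A=B^n\cap\Big(\{0\}\times\tfrac1N\Z\times\R^{n-5}\Big).
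\end{align*}
Counting the planes with $|j|\le N/4$ gives the first inequality. The set $B_{1/N}(\sing A)$ contains $B_{1/2}\cap\{|y|<\frac1{2N}\}$, which gives the second.
\end{proof}

\begin{remark}
Since $\mathfrak{sp}(2)\cong\mathfrak{so}(5)$ is simple, a nontrivial homomorphism $Sp(2)\to G$ preserves the Yang-Mills equation and multiplies $|F_A|^2$ and $T_A$ by a positive constant. Both theorems therefore hold, with other constants, for $SO(m)$ with $m\ge5$, $SU(m)$ with $m\ge4$, and $Sp(m)$ with $m\ge2$.
\end{remark}

\end{document}
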